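\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Lem}{Lemma}
\newtheorem{The}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prob}{Problem}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\con}{\operatorname{con}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\pt}{\par\smallskip$\bullet$ }

\title[Commensurated subgroups over function fields]{Commensurated subgroups of arithmetic groups\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global field of positive characteristic, let $\bG$ be an absolutely almost simple simply connected $K$-group, and let $\Gamma$ be an $S$-arithmetic subgroup of rank $\ge2$. We prove that every subgroup commensurated by $\Gamma$ is $S'$-arithmetic for some $S'\subseteq S$. This settles the commensurated subgroup problem of Margulis and Zimmer over function fields. There is no restriction on the characteristic, on the type of $\bG$, or on the local ranks. In particular, cocompact lattices and $\SL_2(\mathbb F_q[t,t^{-1}])$ are covered. Earlier, the answer was known for Chevalley groups of rank $\ge2$ and one place.
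\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a global field of positive characteristic, let $\bG$ be an absolutely almost simple simply connected group over $K$, and let $S$ be a finite set of places of $K$. Denote by $\cO_S$ the ring of $S$-integers and put $G_v=\bG(K_v)$. A subgroup $\Gamma\le\bG(K)$ is {\it $S$-arithmetic\/} if it is commensurable with $\bG(\cO_S)$. Its {\it rank\/} is the sum of the $K_v$-ranks of $\bG$ over $v\in S$. Our general reference for these groups is \cite{Ma}, which also contains the following theorem.

\begin{The}[Margulis]\label{T1}
If $\Gamma$ has rank $\ge2$, then every normal subgroup of $\Gamma$ is finite or has finite index.
\end{The}

A subgroup $\Lambda\le\Gamma$ is {\it commensurated\/} if it is commensurable with all its conjugates. Theorem~\ref{T1} does not extend literally to such subgroups, because $\Gamma\cap\bG(\cO_{S'})$ is commensurated for every $S'\subseteq S$. In the late 1970s Margulis and Zimmer asked whether there are any other examples. The problem is formulated for all global fields by Shalom and Willis \cite{SW}.

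Over number fields, Venkataramana \cite{Ve} treated the groups $\bG(\mathbb Z)$ of $\mathbb Q$-rank $\ge2$, and Shalom and Willis treated most Chevalley groups. Recently Shalom, Venkataramana and Willis \cite{SVW} covered all isotropic groups of archimedean rank $\ge2$. Over function fields, the only result known to us is \cite[Theorem~6]{SVW}, on Chevalley groups of rank $\ge2$ with $|S|=1$. The stronger ``outer'' property established in \cite{SW} is false in positive characteristic, as is pointed out there.

Here we solve the problem over all function fields. We abbreviate ``second countable, totally disconnected, locally compact'' to {\it t.d.l.c.}

\begin{The}\label{T2}
Let $\Gamma$ be an $S$-arithmetic group of rank $\ge2$. Let $\varphi:\Gamma\to H$ be a homomorphism with dense image into a t.d.l.c.\ group, and let $V\le H$ be a compact open subgroup. If $\Lambda=\varphi^{-1}(V)$ is unbounded in every non-compact $G_v$, $v\in S$, then $H$ is compact.
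\end{The}

Every commensurated subgroup arises as such a preimage. Theorem~\ref{T2}, applied to several auxiliary groups, leads to the complete answer.

\begin{The}\label{T3}
Let $\Gamma$ be an $S$-arithmetic group of rank $\ge2$ and let $\Lambda\le\Gamma$ be commensurated. Then $\Lambda$ is commensurable with $\bG(\cO_{S'})$, where $S'$ is the set of those $v\in S$ for which $\Lambda$ is unbounded in $G_v$.
\end{The}

The passage from Theorem~\ref{T2} to Theorem~\ref{T3} resembles an argument of Hazrat, Vavilov and Zhang \cite[\S\S3--4]{HVZ}. They do not compute the commutator of an element of a Levi subgroup with an element of the unipotent radical. They place it both in the radical and in a congruence subgroup, and use the fact that the intersection is small. Modulo the normal closure of such intersections, what remains is central. For us the congruence subgroup is the kernel $C$ of a map $H\to G_v$, and the unipotent radical is a contraction group $N$ in $H$. The inclusion
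$$[C,N]\le C\cap N$$
is applied twice, and each time it reduces the question to a central extension. Since $H$ is not algebraic, the groups $N$ have to be constructed first. They also drive the proof of Theorem~\ref{T2}.

In \S1 we collect the tools. In \S2 we construct the contraction groups, and in \S3 we use them to show that the indices $[\Lambda:\Lambda\cap{}^\gamma\Lambda]$ grow subexponentially for typical $\gamma$. Theorems~\ref{T2} and~\ref{T3} are proved in \S4 and \S5. Some comments and questions are gathered in \S6.

\section{Some preliminary facts}

We write ${}^xy=xyx^{-1}$. In estimates, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Algebraic groups}
We discard the places with compact $G_v$ and, passing to a subgroup of finite index, assume that $\Gamma\le\bG(\cO_S)$. Put $G=\prod_{v\in S}G_v$. Let $X=\Gamma\backslash G$, with invariant probability measure $\mu$. The group $G$ acts on functions by $(gf)(x)=f(xg)$, and $\pi$ is its representation on the functions of mean zero in $L^2(X)$.

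The following facts are standard, see \cite{Ma,Pr}. The group $\Gamma$ is finitely generated and Zariski dense. It is dense in each $G_v$ if $|S|\ge2$. By Theorem~\ref{T1} its abelianisation is finite. Proper normal subgroups of $G_v$ are central, and proper open subgroups are compact. By the Howe--Moore theorem, each $G_v$ is mixing on $X$.

Fix an embedding $\bG\le\SL_N$. Let $\|g\|$ be the largest absolute value of an entry of $g$, over all $v\in S$. Put
$$|g|=\log\max(\|g\|,\|g^{-1}\|),\qquad G(m)=\{g:\|g-1\|\le e^{-m}\}.$$
Then ${}^gG(m+2|g|)\le G(m)$. The word length of $\gamma\in\Gamma$ is at most $C|\gamma|+C$, by \cite{LMR}.

Choose a maximal split torus and positive roots in each factor. Let $A\le G$ be generated by the values of cocharacters at uniformisers, and let $A^+$ be its closed positive chamber. Choose non-trivial elements $a_1,a_2,\ldots$ of $A^+$, one on each edge. There are at least two of them, and each lies in a single factor. For $b\in A^+$, let $e^{h(b)}$ be the modulus of conjugation by $b$ on the maximal unipotent subgroup.

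To $a=a_i$ we attach the maximal parabolic subgroup $Q=LU$ of $G$, where $L$ is the centraliser of $a$ and $U$ is expanded by $a$. Thus $L$ contains all the other factors of $G$. Let $e^{\chi(q)}$ be the modulus of $q\in Q$ on $U$. Then $\chi(a)=h(a)$, whereas $\chi(a_j)<h(a_j)$ for $j\ne i$. Every continuous homomorphism $Q\to\mathbb R$ is a multiple of $\chi$.

There are arbitrarily small compact open subgroups $J\le G$ having an Iwahori decomposition with respect to all standard parabolic subgroups. For such a $J$ and $b\in A^+$ one has $[J:J\cap{}^bJ]=e^{h(b)}$. Mixing implies that $\Gamma$ meets $g'Jb^nJg^{-1}$ for regular $b$, any $g,g'$ and large $n$. Hence $\Gamma$ acts minimally on the flag varieties of $G$.

\subsection{Decay of matrix coefficients}
Over number fields the next lemma is essentially Clozel's theorem \cite{Cl}. We know of no reference for function fields, so we deduce it from known results.

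\begin{Lem}\label{L1}
If $f,f'\in L^2(X)$ are $G(m)$-invariant and have mean zero, then
$$|\langle gf,f'\rangle|\le Ce^{Cm-c|g|}\|f\|\|f'\|.$$
Consequently, $\pi^{\otimes p}$ is tempered for some even $p$.
\end{Lem}

\begin{proof}
The second claim follows from the first by \cite{CHH}. The first can be proved one factor at a time, and it suffices to show that $G_v$ has a spectral gap on $X\times X$. Indeed, let $\Pi_J$ be the projection onto the $(J\cap G_v)$-invariant vectors of $\pi\otimes\bar\pi$. The operators $\Pi_Jb\Pi_J$ are multiplicative in $b\in A^+\cap G_v$. For $a_i\in G_v$ and large $n$, the group $J\cap G_v$ and its conjugate by $a_i^n$ generate $G_v$, so the gap gives $\|\Pi_Ja_i^n\Pi_J\|<1$. Hence coefficients of $(G(0)\cap G_v)$-invariant vectors of $\pi\otimes\bar\pi$ decay exponentially. Apply this to the orthogonal projections onto the spans of the $(G(0)\cap G_v)$-orbits of $f$ and $f'$, which have rank at most $Ce^{Cm}$.

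A spectral gap passes to an ergodic extension of finite degree $n$, compare \cite{AE}. Otherwise the extension has almost invariant sets of measure $\le1/2$. By ergodicity they become asymptotically independent. Intersecting boundedly many of them, we get almost invariant sets of measure $\le1/2n$, and their images contradict the gap in the base. So we may assume that $\Gamma=\bG(\cO_S)$. Then $L^2(X)$ embeds in $L^2[\bG]$, where $[\bG]=\bG(K)\backslash\bG(\mathbb A)$.

\pt If $G_v$ has rank $\ge2$, the gap follows from property (T).

\pt If $\bG$ has type $\mathrm A_1$, then the orthogonal complement of the constants in $L^2[\bG]$ is tempered at $v$. This is Drinfeld's theorem \cite{Dr}, combined with the spectral decomposition and the Jacquet--Langlands correspondence.

\pt If $\bG$ is $K$-isotropic, there is a $K$-homomorphism $\SL_2\to\bG$ with finite kernel \cite[7.2]{BT}. We repeat the argument of Burger and Sarnak \cite{BS}. Let $f$ be locally constant and compactly supported on $[\bG]$, and let $y\in\SL_2(K_v)$. Average $(yf)\bar f$ over larger and larger double cosets at an isotropic place $u\ne v$. By mixing, the averages converge pointwise and boundedly to $\langle yf,f\rangle$. Integrating over $[\SL_2]$, we express $\langle yf,f\rangle$ as a limit of averages of diagonal coefficients of $L^2[\SL_2]$. So $\pi|_{\SL_2(K_v)}$ is weakly contained in the sum of the trivial and the regular representation. It has no invariant vectors, hence it is tempered, and the gap follows.

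\pt It remains to treat anisotropic $\bG$ with $G_v$ of rank one. By Harder \cite{Ha} the type is $\mathrm A_{n-1}$, and we may assume $n\ge3$. The minimal parabolic subgroup of $G_v$ has block type $(j,n-2j,j)$, and $n-j\ge2$. Let $\Pi\ne1$ be automorphic with $\Pi_v$ non-tempered. Then $\Pi_v$ is the Langlands quotient induced from $\tau\otimes\delta^{s/2}$, where $\tau$ is tempered, $\delta$ is the modular character and $0<s<1$. It is enough to bound $s$ away from $1$.

The {\it exponent\/} of a semisimple local parameter is the multiset of the $n$ numbers $\log_q|\lambda|$, normalised to have sum zero, where $\lambda$ runs over the Frobenius eigenvalues and $q$ is the order of the residue field. It is unchanged by finite field extensions. The Genestier--Lafforgue parametrisation \cite{GL} is compatible with twists and parabolic induction, and the parameter of $\tau$ is the semisimplification of a tempered $L$-parameter \cite{GHS}. Put $x=s(n-j)/2$. Then the exponent of $\Pi_v$ consists of $j$ elements of $x+\frac12\mathbb Z$ with mean $x$, of $j$ elements of $-x+\frac12\mathbb Z$, and of elements of $\frac12\mathbb Z$.

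By \cite{VL,GL}, the local parameters of $\Pi$ are the semisimplified restrictions of one semisimple global parameter. Over a finite extension of $K$ it lifts to $\SL_n$, and by \cite[VII.6]{LL} the lift is a sum of $\iota$-pure representations. Let $u$ be a split place where everything is unramified. By \cite[1.8.4]{De}, the exponent at $v$ is obtained from that at $u$ by replacing groups of equal entries with strings of step $1$ centred at these entries. So in each class modulo $\frac12\mathbb Z$ the two exponents have the same mean. By Tadi\'c's description of the unitary dual \cite{Ta}, the exponent at $u$ is a union of strings of step $1$ with centres in $(-\frac12,\frac12)$. Hence all these means lie in $(-\frac12,\frac12)$. This excludes $\frac{n-j}2-\frac14<x<\frac{n-j}2$.
\end{proof}

Let $a=a_i$ and $J_L=J\cap L$. For $b\in A^+$, let $\eta_b$ be the $J_L$-biinvariant probability measure on $J_LbJ_L$.

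\begin{Lem}\label{L2}
Put $k=p^2$. For $1\le n\le k$ one has
$$\|\pi^{\otimes n}(\eta_b)\|^2\le C(1+|b|)^C\exp\big(-\tfrac nk(h(b)-\chi(b))\big).$$
\end{Lem}

\begin{proof}
Let $\lambda$ be the regular representation of $L$. Harish-Chandra's estimate gives $\|\lambda(\eta_b)\|^2\le C(1+|b|)^Ce^{\chi(b)-h(b)}$. For $n\ge p$ the representation $\pi^{\otimes n}|_L$ is tempered. For $n<p$, Jensen's inequality applied to real vectors gives $\|\pi^{\otimes n}(\eta_b)\|\le\|\lambda(\eta_b)\|^{1/p}$, as in \cite{Ne}.
\end{proof}

\subsection{A fundamental domain}
For $x\in X$, let $\rho(x)$ be the least value of $|g|$ with $x=\Gamma g$. Apply Lemma~\ref{L1} to the sets $\{\rho>t\}$ and $\{\rho\le t_0\}$, where $t_0$ is fixed. It shows that $\mu\{\rho>t\}$ decays exponentially, so $\rho\in L^2(X)$.

Choose $m_0$ with $\Gamma\cap G(m_0)=1$. Then $G(m_0+2t)$ acts freely on $\{\rho=t\}$. Lift each of its orbits to a coset of elements of length $t$. The lifts form a fundamental domain. Thus we get a map $\sigma:G\to\Gamma$ with $\sigma(\gamma g)=\gamma\sigma(g)$ such that, for $x=\Gamma g$,
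\begin{equation}\label{dom}
|\sigma(g)^{-1}g|=\rho(x),\qquad \sigma\text{ is constant on }gG(m_0+2\rho(x)).
\end{equation}
In particular, the word length of $\sigma(g)^{-1}\sigma(gg')$ is square-integrable in $x$, uniformly for $g'$ in compact sets.

\subsection{Totally disconnected groups}
A t.d.l.c.\ group is {\it locally elliptic\/} if each compact subset lies in a compact subgroup. This property passes to closed subgroups and to extensions. Every t.d.l.c.\ group has a largest closed normal locally elliptic subgroup, its {\it radical\/}, and the quotient has trivial radical \cite[4.D]{CH}.

The closure of an increasing union of compact subgroups is locally elliptic. Indeed, let $W$ be compact open in the closure and let $\Omega=W\Omega W$ be compact and symmetric. Write $\Omega=FW$, with $F$ a finite subset of the union. Then $\Omega^n=F^nW$, and $F$ lies in a compact subgroup.

For an element $y$ of a t.d.l.c.\ group $H$, put $\con(y)=\{u:{}^{y^n}u\to1\}$. Let $\lev(y)$ consist of the elements whose orbit under conjugation by $\langle y\rangle$ is relatively compact. We need the following results of Willis and Baumgartner, see \cite{Wi} and \cite[\S3]{BW}.

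\smallskip
(W1) There is a compact open $W$ with $W\cap{}^{y^n}W=\bigcap_{j=0}^n{}^{y^j}W$ for all $n\ge0$. The same holds for any automorphism in place of $y$.

(W2) The subgroup $\lev(y)$ is closed and normalises $\con(y^{\pm1})$. The groups $\overline{\con(y^{\pm1})}\cap\lev(y)$ are equal and compact.

(W3) A quotient map sends $\con(y)$ onto the contraction group of the image of $y$.

\begin{Lem}\label{L3}
A probability measure $\tau$ on $H$ which is invariant under conjugation by $y$ is carried by $\lev(y)$.
\end{Lem}

\begin{proof}
Take $W$ from (W1) and put $W_0=\bigcap_{j\in\mathbb Z}{}^{y^j}W$. By Poincar\'e recurrence and (W1), for $\tau\times\tau$-almost all $(u,u')$ the inclusion $u^{-1}u'\in W$ implies $u^{-1}u'\in W_0$. So $\tau$ is carried by countably many cosets of $W_0$ of positive measure. They are permuted by $y$, necessarily with finite orbits.
\end{proof}

\subsection{Commensurated subgroups}
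Let $\Lambda\le\Gamma$ be commensurated. The closure $H_\Lambda$ of $\Gamma$ in the symmetric group of $\Gamma/\Lambda$ is t.d.l.c., and $\Lambda$ is the preimage of a compact open subgroup \cite[\S3]{SW}. If $\Lambda$ is infinite, it is Zariski dense, since $\Gamma$ normalises the identity component of its Zariski closure. It then contains an element of infinite order, because torsion subgroups of $\bG(K)$ have finite exponent.

In the next lemma, Jacobians refer to the Haar measure on the open cell of $G/Q$.

\begin{Lem}\label{L4}
Let $\Lambda$ be unbounded in $G_v$, and let $a=a_i\in G_v$. After conjugating $A$ and $Q$, we can choose $J$ with $\Gamma\cap J=1$ and $\lambda_1,\lambda_2\in\Lambda$ which map $B=JQ/Q$ onto disjoint subsets of $B$, with the same constant Jacobian.
\end{Lem}

\begin{proof}
Take an absolutely irreducible representation $E$ of $G_v$ whose highest weight space is a line with stabiliser $Q\cap G_v$. Let $\Sigma$ be the closure of $K_v\cdot\Lambda$ in $\operatorname{End}E$. Let $r$ be the least rank of a non-zero element of this semigroup. Since $\Lambda$ is unbounded, $r<\dim E$. By the Cartan decomposition, an element of rank $r$ is a multiple of $g_1Pg_2$, where $g_1,g_2\in G_v$ and $P$ is the projection onto the sum $E'$ of the weight spaces whose weights are congruent to the highest one modulo a proper set $\Theta$ of simple roots.

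The set of images of the rank $r$ elements of $\Sigma$ is closed. It does not change when $\Lambda$ is replaced by a subgroup of finite index, so it is $\Gamma$-invariant. By minimality it contains all $gE'$, $g\in G_v$. Hence $PgP$ has rank $0$ or $r$ for every $g\in G_v$.

Suppose that $r>1$. Then $\Theta$ contains the simple root attached to $Q$. Take a simple root $\alpha\notin\Theta$ adjacent to its component in $\Theta$, and let $g$ represent the reflection in $\alpha$. Then $PgP$ is non-zero on the highest line and vanishes on the lowest weight space of $E'$, a contradiction. So $r=1$. By irreducibility some rank one element of $\Sigma$ has non-zero trace. Hence some $\lambda\in\Lambda$ has an attracting fixed point in $G/Q$, and we may assume that it is $Q$.

Take $J$ so small that $B$ lies in a $\lambda$-invariant neighbourhood of $Q$ which is attracted to $Q$, and on which the Jacobian of $\lambda$ is constant. By Zariski density there is $\lambda'\in\Lambda$ with $\lambda'Q\in B\setminus\{Q\}$. For large $n$, the elements $\lambda^n$ and $\lambda'\lambda^n$ map $B$ onto disjoint subsets of $B$ with constant Jacobians. Let $\lambda_1,\lambda_2$ be their products in the two orders.
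\end{proof}

\begin{Lem}\label{L5}
If $\Lambda$ is infinite and bounded in $G_v$, then its closure in $G_v$ is open.
\end{Lem}

\begin{proof}
Here $|S|\ge2$. By Pink \cite[Theorem~0.2]{Pi} there are a closed subfield $E$ of finite index in $K_v$, an absolutely almost simple simply connected $E$-group $\mathbf H$ and an isogeny $\iota:\mathbf H_{K_v}\to\bG_{K_v}$ with the following property. The closed commutator subgroup of $\overline\Lambda$, and hence that of any open subgroup of $\overline\Lambda$, is commensurable with the image of a compact open subgroup of $\mathbf H(E)$.

Thus each $\gamma\in\Gamma$ induces an isomorphism between compact open subgroups of $\mathbf H(E)$. It extends to an automorphism $\alpha$ of $\mathbf H(E)$, by \cite[Corollary~0.3]{Pi}. For $y\in\mathbf H(E)$, the elements ${}^\gamma\iota(y)$ and $\iota(\alpha(y))$ act in the same way on a Zariski dense subgroup, so they differ by a central element. Therefore the closed group $\iota(\mathbf H(E))Z(G_v)$ is normalised by $\Gamma$, hence by $G_v$, and so equals $G_v$. Now apply the open mapping theorem.
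\end{proof}

\section{Indices and contraction groups}

Let $\varphi:\Gamma\to H$ be a homomorphism with dense image into a t.d.l.c.\ group, let $V\le H$ be compact open, and put $\Lambda=\varphi^{-1}(V)$. We often omit $\varphi$. Since $\Gamma$ has finite abelianisation, every continuous homomorphism $H\to\mathbb R$ is zero. In particular, $H$ is unimodular.

For a compact subgroup $M$ and an open subgroup $W$, put $i(M,W)=\log[M:M\cap W]$. This quantity increases with $M$, and
\begin{equation}\label{chain}
i(M,W\cap W')=i(M,W)+i(M\cap W,W').
\end{equation}
It follows that $d(\gamma)=i({}^\gamma V,V)$ is a length function on $\Gamma$. It vanishes on $\Lambda$. For a closed subgroup $M$ and compact open subgroups $W,W'$, put
$$\beta_M(W',W)=i(M\cap W',W)-i(M\cap W,W').$$
This is the logarithm of the ratio of the Haar measures of $M\cap W'$ and $M\cap W$ in $M$. So it is additive along chains, and $|\beta_M({}^\gamma V,V)|\le d(\gamma)$. It depends only on which cosets of $W\cap W'$ in $W\cup W'$ meet $M$. Hence it is continuous in $M$ for the Chabauty topology.

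A {\it field\/} is a measurable map $M$ from $G$ to the closed subgroups of $H$ with $M(\gamma g)={}^\gamma M(g)$. Fields equal almost everywhere are identified, and $G$ acts on them by $(g'M)(g)=M(gg')$. Indices of fields are functions on $X$, and we write $I(M,W)=\int_Xi(M,W)\,d\mu$.

Let $\mathsf V$ be the field $g\mapsto{}^{\sigma(g)}V$. By \S1.3, the functions $i(g\mathsf V,\mathsf V)$ are bounded in $L^2(X)$ for $g$ in compact sets. The function $D(g)=I(g\mathsf V,\mathsf V)$ is a length function on $G$. The {\it drift\/} of $g$ is
$$\ell(g)=\lim_{n\to\infty}D(g^n)/n.$$

For a single automorphism, the growth rate of indices equals the modulus on the closure of a contraction group \cite{BW}. Here is a measurable version of this fact.

\begin{The}\label{T4}
Let $a=a_i$, with parabolic subgroup $Q$. There is a $Q$-invariant field $N$ of locally elliptic subgroups such that
$$\int_X\beta_N(a\mathsf V,\mathsf V)\,d\mu=\ell(a).$$
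\end{The}

\begin{proof}
Take a countable dense subgroup of $L$ containing $a$. Let $\mathcal W$ be the family of finite intersections of translates of $\mathsf V$ by this subgroup. Indices between members of $\mathcal W$ are integrable. For $W\in\mathcal W$, put
$$W_n=a^nW,\qquad W_{[m,n]}=\bigcap_{j=m}^nW_j,\qquad T_n=W_{[n,\infty)},\qquad M_W=\overline{\bigcup_nT_n}.$$
The field $M_W$ is $a$-invariant and locally elliptic, and $I(W_n,W_0)/n\to\ell(a)$.

The numbers $\varepsilon_j=I(W_{[1,j]},W_0)$ decrease to $\varepsilon=I(T_1,W_0)$. By (\ref{chain}) and the invariance of $\mu$,
$$I(W_n,W_{[0,n-1]})=\varepsilon_1+\cdots+\varepsilon_n,\qquad I(T_n,W_{[0,n-1]})=n\varepsilon.$$
Apply (\ref{chain}) to $W_0\cap W_{[1,n-1]}$ and use $T_n\le W_n$. This gives
$$0\le I(W_n,W_0)-I(T_n,W_0)\le\sum_{j=1}^n(\varepsilon_j-\varepsilon)=o(n).$$
Hence $I(T_n,W_0)/n\to\ell(a)$. On the other hand,
$$I(T_n,W_0)-I(T_{n-1},W_0)=I(T_n,W_0)-I(T_n,W_1)=\int_X\beta_{T_n}(W_1,W_0).$$
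By dominated convergence, the right hand side tends to $\int\beta_{M_W}(aW,W)$. So this integral equals $\ell(a)$. Replacing $W$ by $\mathsf V$ in both arguments changes the integrand by $af-f$, where $f=\beta_{M_W}(\mathsf V,W)$ is integrable. Thus $\int\beta_{M_W}(a\mathsf V,\mathsf V)=\ell(a)$.

Put $N=\bigcap_{W\in\mathcal W}M_W$. This is the limit of a decreasing sequence of fields $M_W$, so the required equality holds. The chosen subgroup of $L$ permutes the $M_W$ and fixes $N$. Since translations are continuous in measure, $N$ is $L$-invariant.

Finally, let $u\in U$ and $l\in L$. The element $(a^nl)^{-1}u(a^nl)$ lies in $G(cn)$ for large $n$, while $\rho(xa^nl)=o(n)$ for almost all $x$. By (\ref{dom}), $\sigma(gua^nl)=\sigma(ga^nl)$ for almost all $g$ and all large $n$. Hence $uM_W=M_W$ for all $W\in\mathcal W$.
\end{proof}

Higher rank enters through the familiar trick with commuting elements.

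\begin{Lem}\label{L6}
There is a measurable function $\Phi:G\to\mathbb R$ such that, for $q\in Q$, $\gamma\in\Gamma$ and almost all $g$,
$$\Phi(gq)=\Phi(g)-\frac{\ell(a)}{h(a)}\chi(q),\qquad|\Phi(\gamma g)-\Phi(g)|\le d(\gamma).$$
\end{Lem}

\begin{proof}
Put $f_l=\beta_N(l\mathsf V,\mathsf V)\in L^2(X)$ for $l\in L$. Then $f_a+af_l=f_l+lf_a$. By Lemma~\ref{L2} there is $\eta=\eta_b$ with $\|\pi(\eta)\|<1$. Integrating over $l$ we get $(1-\eta)f_a=(1-a)\int f_l\,d\eta$. Since $1-\pi(\eta)$ is invertible and commutes with $a$, it follows that $f_a=\ell(a)+aF-F$ for some $F\in L^2(X)$. Put
$$\Phi(g)=F(\Gamma g)+\beta_{N(g)}(V,\mathsf V(g)).$$
Then $\Phi(ga)=\Phi(g)-\ell(a)$. Moreover, $\Phi(\gamma g)-\Phi(g)=\beta_{N(g)}({}^{\gamma^{-1}}V,V)$. This gives the inequality, and shows that $\Delta_q=q\Phi-\Phi$ is a function on $X$ for every $q\in Q$.

For $l\in L$ the function $\Delta_l$ is $a$-invariant, hence constant. For $u\in U$ we have $\Delta_u=a^n\Delta_{a^{-n}ua^n}$, which tends to $0$ in measure. Thus $q\mapsto\Delta_q$ is a continuous homomorphism $Q\to\mathbb R$, and it is determined by its value at $a$.
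\end{proof}

\section{Vanishing of the drift}

\begin{The}\label{T5}
If $\Lambda$ is unbounded in every $G_v$, then $D(g)=o(|g|)$.
\end{The}

The proof compares gains and costs. Elements of $\Lambda$ increase $\Phi$ at no cost, but they move points into a small subset of $G/Q$. We spread this subset over an open set with the help of $L$, and show that this costs less than was gained. For this, $L$ must spread sets as fast as in a tempered representation. We achieve it by imitating a power of $X$ inside $X$.

\begin{proof}
By the Cartan decomposition it suffices to show that all $\ell(a_j)$ vanish. Suppose not, and choose $a=a_i$ with the largest ratio $\ell(a_i)/h(a_i)$. Divide $d$, $\ell$ and $\Phi$ by this ratio, and take $z=a_j$ with $j\ne i$. Then
$$\ell(a)=h(a)=\chi(a),\qquad\ell(z)\le h(z).$$
Take $J,B,\lambda_1,\lambda_2$ from Lemma~\ref{L4}. The conjugation made there does not affect drifts. Identify $J$ with $Y=\Gamma J\subseteq X$, and identify functions on $B$ with $(J\cap Q)$-invariant functions on $X$ supported in $Y$.

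The restriction of $\Phi$ to $J$ defines a function on $B$. If $\gamma x=x'q$ with $x,x'\in J$ and $q\in Q$, then the Jacobian of $\gamma$ at $xQ$ is $e^{-\chi(q)}$. So if $\gamma$ maps $B$ into $B$ with constant Jacobian $e^{-s}$, Lemma~\ref{L6} gives
\begin{equation}\label{gain}
\Phi(\gamma\xi)\ge\Phi(\xi)+s-d(\gamma)\quad\text{for almost all }\xi\in B.
\end{equation}

\pt {\it Typical elements.} For $b\in A^+$ put $\Gamma_b=\Gamma\cap JbJ$. By the Iwahori decomposition, each $\gamma\in\Gamma_b$ maps $B$ into $B$ with Jacobian $e^{-\chi(b)}$. The set $Y\cap Yb^{-1}$ is the disjoint union of the sets $\{x\in J:xb\in\gamma J\}$, $\gamma\in\Gamma_b$. Each of them is a coset of $J\cap{}^bJ$, and $x\mapsto\gamma^{-1}xQ$ maps it uniformly onto $B$. Therefore, for a density $f$ on $B$,
\begin{equation}\label{hecke}
1_Y\cdot\eta_bf=e^{-h(b)}\sum_{\gamma\in\Gamma_b}\gamma_*f,
\end{equation}
where $\gamma_*$ is the push-forward of densities. By mixing, $e^{-h(b)}|\Gamma_b|\to\mu(Y)$ as $b\to\infty$.

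On the piece indexed by $\gamma$ we have $i(b\mathsf V,\mathsf V)=d(\gamma)+O(1)$. So, by the subadditive ergodic theorem, if $b\ne1$ is fixed and $\gamma$ is uniform in $\Gamma_{b^n}$, then
\begin{equation}\label{cost}
d(\gamma)/n\to\ell(b)\quad\text{in probability.}
\end{equation}

\pt {\it Elements of $\Lambda$.} Let $e^{-\theta}$ be the Jacobian of $\lambda_1,\lambda_2$, and put $t=\theta-\log2\ge0$. Let $m$ be a large integer. The $2^m$ words $w$ of length $m$ in $\lambda_1,\lambda_2$ have pairwise disjoint images $wB$. Let $E\subseteq Y$ correspond to their union, and put $\omega=\mu(Y)^{-1}e^{tm}1_E$. Then $\int\omega\,d\mu=1$.

For $x\in E$ there are a unique word $w$ and some $q(x)\in Q$ with $xq(x)\in wJ$. We have $|q(x)|=O(m)$, and the same $q(x)$ works on the whole coset $xG(Cm)$. We choose it constant on these cosets. Let $l(x)\in L$ be its Levi component. The average of the densities $w_*f$ is $e^{tm}1_E(x)f(xq(x))$.

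Let $k$ be as in Lemma~\ref{L2}. The integers $n_2,\ldots,n_k$ will be large constant multiples of $m$. Define $f_1=\omega$ and
$$f_j(x)=\omega(x)f_{j-1}(xq(x)a^{n_j})=\omega(x)f_{j-1}(xl(x)a^{n_j}).$$
The second equality holds because $a^{-n_j}$ conjugates the unipotent component of $q(x)$ into $J\cap U$. By (\ref{hecke}), up to a factor $1+o(1)$ and the normalisation of the measure on $B$, the function $f_k$ is the density of
$$w_k\gamma_k\cdots w_2\gamma_2w_1\xi_0.$$
Here the words $w_j$, the elements $\gamma_j\in\Gamma_{a^{n_j}}$ and the point $\xi_0\in B$ are uniform and independent.

\pt {\it A model on $X^k$.} Let $G$ act diagonally on $X^j$. Define $\Psi_1=\omega$ and
$$\Psi_j(x,y)=\omega(x)\Psi_{j-1}(yl(x)),\qquad x\in X,\ y\in X^{j-1}.$$
We claim that for every $R$ one can choose the constants $n_2/m,\ldots,n_j/m$ so that, for large $m$,
\begin{equation}\label{model}
|\langle lf_j,f_j\rangle-\langle l\Psi_j,\Psi_j\rangle|\le e^{-Rm}\quad\text{for all }l\in L,\ |l|\le Rm.
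\end{equation}
This is trivial for $j=1$. For $j>1$, write $\omega=\sum\omega_{l'}$ according to the value $l'$ of $l(x)$. There are $e^{O(m)}$ terms, and $|l'|=O(m)$. Then
\begin{align*}
\langle lf_j,f_j\rangle&=\sum_{l',l''}\int_X(l\omega_{l'})\,\omega_{l''}\cdot a^{n_j}\big((ll'f_{j-1})(l''f_{j-1})\big),\\
\langle l\Psi_j,\Psi_j\rangle&=\sum_{l',l''}\langle l\omega_{l'},\omega_{l''}\rangle\langle ll'\Psi_{j-1},l''\Psi_{j-1}\rangle.
\end{align*}
First choose $n_2,\ldots,n_{j-1}$ so that (\ref{model}) holds for $j-1$ with a much larger constant than $R$. Now the functions $(l\omega_{l'})\omega_{l''}$ and $(ll'f_{j-1})(l''f_{j-1})$ are bounded by $e^{C'm}$ and invariant under $G(C'm)$, where $C'$ does not depend on $n_j$. By Lemma~\ref{L1}, each integral equals $\langle l\omega_{l'},\omega_{l''}\rangle\langle ll'f_{j-1},l''f_{j-1}\rangle$ up to an error $e^{O(m)-cn_j}$. Taking $n_j/m$ large proves the claim.

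\pt {\it Spreading.} Let $b=z^r$, where $r$ is the least integer with
$$h(b)-\chi(b)\ge k(t+\tfrac12)m.$$
Decompose $\Psi_k=\sum\Psi^P$ over the subsets $P\subseteq\{1,\ldots,k\}$. Here $\Psi^P$ depends only on the variables in $P$ and has mean zero in each of them. Thus $\Psi^\varnothing=1$, and $\Psi^P$ lies in a copy of $\pi^{\otimes|P|}$.

Go through the variables of $\Psi_k$ from the last to the first. Integrate out those not in $P$, and for those in $P$ bound the corresponding factor by $\|\omega\|_\infty$. We see that the marginal of $\Psi_k$ on $P$ is a probability density bounded by $\|\omega\|_\infty^{|P|}$. Hence $\|\Psi^P\|^2\le Ce^{|P|tm}$. By Lemma~\ref{L2},
$$\|\eta_b\Psi^P\|^2\le Cm^Ce^{-|P|m/2}\quad\text{for }P\ne\varnothing.$$
So $\|\eta_b\Psi_k\|\to1$. Since $|b|=O(m)$ independently of the $n_j$, we can use (\ref{model}) to arrange that $\|\eta_bf_k\|\to1$ as well.

Let $\gamma_0$ be uniform in $\Gamma_b$ and independent of the rest, and put
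$$\xi=\gamma_0w_k\gamma_k\cdots w_2\gamma_2w_1\xi_0.$$
By (\ref{hecke}) the density of $\xi$ is bounded in $L^2(B)$ as $m\to\infty$. Therefore $\Phi(\xi)$ is bounded in probability.

\pt {\it The contradiction.} Apply (\ref{gain}) and (\ref{cost}) to each factor. Each $w_j$ increases $\Phi$ by at least $\theta m$. Each $\gamma_j$, $j\ge2$, decreases it by at most $o(m)$, since $\ell(a)=\chi(a)$. Finally, $\gamma_0$ decreases it by at most $h(b)-\chi(b)+o(m)$, since $\ell(z)\le h(z)$. So, with probability tending to $1$,
$$\Phi(\xi)\ge\Phi(\xi_0)+k\theta m-k(t+\tfrac12)m-o(m)=\Phi(\xi_0)+k(\log2-\tfrac12)m-o(m).$$
As $\log2>\frac12$, this is impossible.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

We keep the notation of \S2 and assume that $\Lambda$ is unbounded in every $G_v$. As in the proof of Theorem~\ref{T1}, property (T) is played against a form of amenability.

\begin{Lem}\label{L7}
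The group $H$ has property {\rm(T)}.
\end{Lem}

\begin{proof}
If $|S|=1$, then $\Gamma$ has property (T), and so does $H$. Let $|S|\ge2$ and suppose that $H$ does not have property (T). It is compactly generated, so by \cite[Theorem~6.1]{Sh} it has a unitary representation $\mathcal H$ with non-zero reduced first cohomology.

Let $F$ be a finite symmetric generating set of $\Gamma$. Choose an open normal subgroup $W$ of $V$ lying in all ${}^sV$, $s\in F$, and representatives $R\subseteq\Lambda$ of $V/W$ with $1\in R$. Let $\kappa_0$ be uniform on $F$, and let $\kappa_1$ be the mean of the uniform measures on $R$ and $R^{-1}$. The measure $\kappa=\kappa_1*\kappa_0*\kappa_1$ is symmetric and generating, and its image in $H/V$ is $V$-invariant.

For cocycles put $\langle b,b'\rangle=\sum\kappa(\gamma)\langle b(\gamma),b'(\gamma)\rangle$. The cocycles of $H$ vanishing on $V$ form a Hilbert space, which meets every cohomology class. So it contains some $b\ne0$ orthogonal to the coboundaries $\partial\xi$ of all $V$-invariant vectors $\xi$. By symmetry of $\kappa$,
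$$\langle b,\partial\xi\rangle=-2\Big\langle\sum\kappa(\gamma)b(\gamma),\xi\Big\rangle\quad\text{for all }\xi\in\mathcal H.$$
The vector $\sum\kappa(\gamma)b(\gamma)$ is $V$-invariant, hence zero. Thus $b|_\Gamma$ is orthogonal to all coboundaries of $\Gamma$.

By \S1.3, Shalom's theorem \cite[Theorem~4.1]{Sh} applies to $\Gamma$. It says that, modulo the closure of the coboundaries, $b|_\Gamma$ is a sum of cocycles with values in closed invariant subspaces $\mathcal H_v$, on which the action of $\Gamma$ extends continuously to $G_v$. Now $b(\gamma)$ is fixed by $V\cap{}^\gamma V$. So its projection to $\mathcal H_v$ is fixed by a subgroup of finite index in $\Lambda$, and therefore by $G_v$, by Howe--Moore. Thus the projection of $b|_\Gamma$ to $\mathcal H_v$ is a homomorphism, and it vanishes. It follows that $\langle b,b\rangle=0$, a contradiction.
\end{proof}

Let $H$ act on $L^2(H)$ by conjugation, and normalise the Haar measure so that $V$ has mass $1$. Let $\Pi$ be the representation of $G$ induced from $L^2(H)|_\Gamma$. The map $\xi:g\mapsto1_{\mathsf V(g)}$ is a unit vector of $\Pi$, and by Jensen's inequality
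$$\langle\Pi(g)\xi,\xi\rangle=\int_Xe^{-i(g\mathsf V,\mathsf V)}d\mu\ge e^{-D(g)}.$$
Let $\eta$ be uniform on a symmetric compact open generating subset of $G$ containing $1$. By Theorem~\ref{T5}, $\|\Pi(\eta*\eta)\|^n\ge e^{-o(n)}$. Hence this norm is $1$, and $\Pi$ has almost invariant unit vectors $\xi_j$. We may assume that they are $G(0)$-invariant. By Lemma~\ref{L1}, the functions $g\mapsto\|\xi_j(g)\|$ tend to $1$ in $L^2(X)$. So the vectors $\xi_j(1)\in L^2(H)$ have norms tending to $1$ and are almost invariant under $\Gamma$.

To pass from $\Gamma$ to $H$, put $u_j=|\xi_j(1)|^2\in L^1(H)$. Let $E_W$ denote averaging over a compact open subgroup $W$. If $W\le V$, then $E_V$ is the mean of the operators $E_W\lambda$, where $\lambda\in\Lambda$ runs over representatives of $W\backslash V$. Hence $\|E_Vu_j-E_Wu_j\|_1\to0$. The same then holds for every compact open $W$. As $\gamma E_V=E_{{}^\gamma V}\gamma$, the functions $E_Vu_j$ are almost $\Gamma$-invariant. They are $V$-invariant and $H=\Gamma V$, so their square roots are almost invariant under compact subsets of $H$.

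By Lemma~\ref{L7} there is a conjugation invariant $f\ne0$ in $L^2(H)$. Its coefficient in the regular representation is a continuous class function which vanishes at infinity and is positive at $1$. So all conjugates of some compact open subgroup $W$ lie in one compact set, and the indices $[{}^yW:{}^yW\cap W]$ are bounded. By the theorem of Schlichting and Bergman--Lenstra \cite{BL}, $\Lambda$ is commensurable with a normal subgroup of $\Gamma$. By Theorem~\ref{T1} it has finite index. Hence $H$ is compact, which proves Theorem~\ref{T2}.

\section{Proof of Theorem~\ref{T3} and some corollaries}

We may assume that $\Lambda\le\bG(\cO_{S'})$. If $S'$ is empty, both groups are finite. If $\bG(\cO_{S'})$ has rank $\ge2$, apply Theorem~\ref{T2} to $\Gamma\cap\bG(\cO_{S'})$ and its completion $H_\Lambda$.

There remains the case $S'=\{w\}$, with $G_w$ of rank one. Choose another place $v\in S$ and intersect $\Gamma$ with $\bG(\cO_{\{v,w\}})$. So from now on $S=\{v,w\}$. Fix compact open subgroups $I_v\le G_v$ and $I_w\le G_w$. We may assume that $\Lambda$ lies in $\Gamma_0=\Gamma\cap I_v$, and we must prove that it has finite index there.

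Call a homomorphism $\varphi$ from $\Gamma$ to a t.d.l.c.\ group $H$ {\it admissible\/} if the following holds. The image is dense, preimages of compact open subgroups are infinite, and $\Gamma\to G_v$ factors as $\psi\varphi$, with $\psi:H\to G_v$ continuous, open and surjective. Put $C=\ker\psi$. Admissibility is preserved on factoring out a closed normal subgroup of $H$ contained in $C$.

By Lemma~\ref{L5}, the closure of $\Gamma$ in $H_\Lambda\times G_v$ is admissible. If its kernel $C$ is compact, then so is $\psi^{-1}(I_v)$, and $[\Gamma_0:\Lambda]<\infty$. Thus it suffices to show that {\it $C$ is compact for every admissible $\varphi$}.

\begin{Lem}\label{L8}
Let $s$ be a measurable $\Gamma$-equivariant map from $G_v$ to a separable metrisable space on which $H$ acts continuously. Then $C$ fixes $s(g)$ for almost all $g$.
\end{Lem}

\begin{proof}
Let $\varphi(\gamma_n)\to y\in C$. Then $\gamma_n\to1$ in $G_v$, so $s(\gamma_ng)\to s(g)$ locally in measure. But $s(\gamma_ng)=\varphi(\gamma_n)s(g)\to ys(g)$. Now let $y$ run over a countable dense subset of $C$.
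\end{proof}

\begin{Lem}\label{L9}
Let $M$ be the centraliser of $C$ in $H$. If $\psi(M)$ is not central in $G_v$, then $C$ is compact.
\end{Lem}

\begin{proof}
As $\psi(M)$ is normal, it equals $G_v$, and $H=CM$. Let $V\le H$ be compact open. The group $\varphi^{-1}(VM)$ is dense in $G_v$. It contains $\varphi^{-1}(V)$, which is infinite and bounded in $G_v$, hence unbounded in $G_w$. By Theorem~\ref{T2}, $H/M$ is compact.

The centre $Z=C\cap M$ of $C$ is central in $H$, and $H/Z\cong G_v\times H/M$. The second continuous cohomology of this product with real coefficients vanishes \cite[X.2]{BoW}. So every continuous homomorphism $Z\to\mathbb R$ extends to $H$, and is therefore zero.

Since $H$ is compactly generated and $G_v$ is compactly presented, $C$ is generated by the $H$-conjugates of a compact set \cite[8.A]{CH}. As $H$ acts on $C$ through the compact group $H/M$, the group $C$ is compactly generated. So is its cocompact subgroup $Z$. A compactly generated abelian group with no non-zero continuous homomorphisms to $\mathbb R$ is compact. Hence $Z$ and $C$ are compact.
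\end{proof}

Here is the first use of the commutator argument.

\begin{Lem}\label{L10}
The group $C$ is locally elliptic.
\end{Lem}

\begin{proof}
Factoring out the radical of $C$, we may assume that it is trivial, and it suffices to show that $C$ is compact. Take $a=a_i\in G_v$ and the field $N$ of Theorem~\ref{T4}. Since $G_w\le Q$, the field $N$ is a function on $G_v$. By Lemma~\ref{L8}, $C$ normalises almost every $N(g)$. Hence
$$[C,N(g)]\le C\cap N(g).$$
The right hand side is closed, normal in $C$ and locally elliptic, so it is trivial. Thus $N(g)$ centralises $C$ and embeds in $G_v$.

If the $\psi(N(g))$ were central, the groups $N(g)$ would be finite of bounded order. Then $n\ell(a)=\int\beta_N(a^n\mathsf V,\mathsf V)$ would be bounded, and $\ell(a)=0$. But $\psi(V)$ is open, so $d(\gamma)\ge i({}^{\gamma}\psi(V),\psi(V))\ge c|\gamma_v|-O(1)$, where $\gamma_v$ is the image of $\gamma$ in $G_v$. By (\ref{dom}) this gives $\ell(a)>0$. So Lemma~\ref{L9} applies.
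\end{proof}

Thus $H_0=\psi^{-1}(I_v)$ is locally elliptic, and $\Gamma_0$ is dense in it. If $\Gamma_0$ is finitely generated, we are done. However, $\SL_2(\mathbb F_q[t])$ is not, and one more step is needed.

Choose $\gamma\in\Gamma\cap I_w$ of infinite order. Put $y=\varphi(\gamma)$. The element $\gamma_v=\psi(y)$ generates an unbounded subgroup. So $\con(\gamma_v)$ and $\con(\gamma_v^{-1})$ are the unipotent radicals of opposite proper parabolic subgroups. They are closed, meet $\lev(\gamma_v)$ trivially, and generate $G_v$, see \cite{Pr} and \cite[Chapter~II]{Ma}.

\begin{Lem}\label{L11}
One has $C\le\lev(y)$.
\end{Lem}

\begin{proof}
The space $\tilde X=\Gamma\backslash(G_w\times H)$ is a principal $C$-bundle over $X$. The groups $G_w$ and $H$ act on it on the right and commute. We first construct a $y$-invariant probability measure on $\tilde X$ lying over $\mu$.

Choose a compact set $\Omega=\Omega I_w\subseteq G_w$ containing $I_w$ such that $Y=\Gamma(\Omega\times I_v)$ has measure $>0.99$. Let $P$ be the operator of averaging over a double coset $\Theta=I_wbI_w$. The set $Y$ consists of finitely many orbits of $I_w\times I_v$. So, by Lemma~\ref{L1}, for large $b$ we have $P1_Y>0.9$ on $Y$, and $P$ has norm $<0.1$ on functions of mean zero.

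By Lemma~\ref{L10}, some compact open $V\le H_0$ contains the image of the finite set of those elements of $\Gamma_0$ whose $w$-component lies in $\Omega(\Theta\cup\{1\})\Omega^{-1}$. Put $\tilde Y=\Gamma(\Omega\times V)\subseteq\tilde X$ and $C_j={}^{y^j}(V\cap C)$. The choice of $V$ has two consequences.

\pt The set $\tilde Yy^{-j}$ meets each fibre in at most one $C_j$-orbit.

\pt If $\tilde x\in\tilde Y$, $z\in\Theta$ and $\tilde xz$ lies over $Y$, then $\tilde xz\in\tilde Y$.

\smallskip
For $0\le j\le n$, let $\Xi\subseteq X$ be the image of $\tilde Y\cap\tilde Yy^{-j}\cap\tilde Yy^{-n}$. This intersection is open, and it contains the base point because $\gamma\in I_w$. By the second property, $P1_\Xi\ge0.7$ on $\Xi$. Therefore
$$0.7\mu(\Xi)\le\langle P1_\Xi,1_\Xi\rangle\le\mu(\Xi)^2+0.1\mu(\Xi),$$
and $\mu(\Xi)\ge0.6$.

Each non-empty fibre of $\tilde Y\cap\tilde Yy^{-n}$ is an orbit of $C_0\cap C_n$. Let $\nu_n$ be the integral against $\mu$ of the uniform probability measures on these fibres. The index of $C_0\cap C_j\cap C_n$ in $C_0\cap C_n$ is bounded by a constant $N_0$ independent of $j$ and $n$. Indeed, it would be $1$ if $C_0$ were replaced by the commensurable subgroup of $C$ provided by (W1). Hence $\nu_n(\tilde Yy^{-j})\ge0.6/N_0$ for $0\le j\le n$.

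So the averages of the translates of $\nu_n$ by $y^j$, $0\le j<n$, have a non-zero vague limit point $\nu$. It is $y$-invariant, and its projection is at most $\mu$. By ergodicity of $\gamma_v$, after normalisation the projection equals $\mu$.

Let $\nu'$ be any other $y$-invariant measure over $\mu$, possibly $\nu$ itself. The fibre product of $\nu$ and $\nu'$ over $X$ is $y$-invariant. Its image under $(\tilde x,\tilde xu)\mapsto u\in C$ is invariant under conjugation by $y$. By Lemma~\ref{L3} it is carried by $C'=C\cap\lev(y)$. Hence, in almost every fibre, $\nu$ and $\nu'$ are carried by one and the same $C'$-orbit.

These orbits define a measurable $\Gamma$-equivariant map $s:G\to H/C'$. Taking for $\nu'$ the translates of $\nu$ by $G_w$, we see that $s$ factors through $G_v$. By Lemma~\ref{L8}, $C$ fixes a point of $H/C'$. Since $C$ is normal, $C=C'$.
\end{proof}

We finish with the second use of the commutator argument. Put $N^\pm=\overline{\con(y^{\pm1})}$. By Lemma~\ref{L11} and (W2), $C$ normalises $N^\pm$, so
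$$[C,N^\pm]\le C\cap N^\pm.$$
The group $N^\pm\cap\lev(y)$ has trivial image in $G_v$. Hence both intersections $C\cap N^\pm$ are equal to the compact group $R$ of (W2). This group is normalised by $C$, $N^+$ and $N^-$. By (W3) these three subgroups generate $H$, so $R$ is normal. In $H/R$ the image of $N^+$ centralises $C/R$, and $\psi(N^+)$ is not central. By Lemma~\ref{L9}, $C/R$ is compact. So $C$ is compact, and Theorem~\ref{T3} is proved.

\begin{Cor}
If $|S|=1$ and $\Gamma$ has rank $\ge2$, then every commensurated subgroup of $\Gamma$ is finite or has finite index. An infinite commensurated subgroup of infinite index in $\SL_2(\mathbb F_q[t,t^{-1}])$ is commensurable with $\SL_2(\mathbb F_q[t])$ or with $\SL_2(\mathbb F_q[t^{-1}])$.
\end{Cor}

The formulation in \cite{SW} also allows infinite sets of places.

\begin{Cor}
Let $S$ be an infinite set of places, and let $\Gamma\le\bG(K)$ be commensurable with $\bG(\cO_S)$. Every commensurated subgroup $\Lambda\le\Gamma$ is commensurable with $\bG(\cO_{S'})$ for some $S'\subseteq S$.
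\end{Cor}

\begin{proof}
Let $\Lambda$ be infinite. It contains an element of infinite order, so $\Lambda\cap\bG(\cO_{S_1})$ is infinite for some finite $S_1\subseteq S$ of rank $\ge2$. By Theorem~\ref{T3}, $\Lambda$ contains a subgroup of finite index in an infinite group $\bG(\cO_{S_2})$, where $S_2\subseteq S_1$. By strong approximation, the closure $\overline\Lambda$ in the adelic group away from $S_2$ is open. By density, $\Lambda$ has finite index in $\bG(K)\cap\overline\Lambda$.

If the projection of $\overline\Lambda$ to some $G_u$ is unbounded, it equals $G_u$. It normalises the open subgroup $\overline\Lambda\cap G_u$, so $G_u\le\overline\Lambda$. At the remaining places the projection is compact, and at almost all of them it is the standard maximal compact subgroup. So $\overline\Lambda$ is the restricted product of some of the $G_u$, $u\in S$, times a compact open subgroup of the remaining factors.
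\end{proof}

\section{Final remarks}

\pt The plan of proving that a completion has property (T) and is amenable goes back to Margulis and Zimmer, see \cite{SW}. Shalom has reported in lectures on results for the property (T) half, so Lemma~\ref{L7} may well be known to him. Measures on $\Gamma$ with $V$-invariant image in $H/V$ are studied in \cite{BHO}.

\pt Theorem~\ref{T3} contains a case of the Greenberg--Shalom problem, for which see \cite{BFML}. Namely, let $\Lambda\le\bG(\cO_{\{w\}})$ be infinite. If its commensurator contains $\bG(\cO_{\{v,w\}})$ for one further isotropic place $v$, then $\Lambda$ is a lattice in $G_w$.

\pt Lemma~\ref{L9} is parallel to the centrality arguments in the congruence subgroup problem. We show that $C$ is compact, but we do not determine it, and the congruence subgroup property is neither used nor proved. Number fields are not treated here.

\pt The automorphic results enter only through Lemma~\ref{L1}. The deepest of them, those of \cite{GL,GHS,VL,LL}, are needed only for anisotropic groups of type $\mathrm A_l$, $l\ge2$, which have rank one at some place of $S$.

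\smallskip
Theorem~\ref{T4} uses very little about $G$, which suggests the following question.

\begin{Prob}
Prove analogues of Theorems~$\ref{T2}$ and~$\ref{T3}$ for Kac--Moody groups over finite fields, and for non-linear irreducible lattices in products of trees.
\end{Prob}

\begin{thebibliography}{99}
\bibitem{AE} M.~Ab\'ert, G.~Elek, Dynamical properties of profinite actions, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{BW} U.~Baumgartner, G.~Willis, Contraction groups and scales of automorphisms of totally disconnected locally compact groups, Israel J. Math. 142 (2004).
\bibitem{BL} G.~Bergman, H.~Lenstra, Subgroups close to normal subgroups, J. Algebra 127 (1989).
\bibitem{BHO} M.~Bj\"orklund, Y.~Hartman, H.~Oppelmayer, Random walks on dense subgroups of locally compact groups, preprint, 2020.
\bibitem{BT} A.~Borel, J.~Tits, Groupes r\'eductifs, Publ. Math. IH\'ES 27 (1965).
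\bibitem{BoW} A.~Borel, N.~Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., AMS, 2000.
\bibitem{BFML} N.~Brody, D.~Fisher, M.~Mj, W.~van Limbeek, Greenberg--Shalom's commensurator hypothesis and applications, arXiv:2308.07785.
\bibitem{BS} M.~Burger, P.~Sarnak, Ramanujan duals II, Invent. Math. 106 (1991).
\bibitem{Cl} L.~Clozel, D\'emonstration de la conjecture $\tau$, Invent. Math. 151 (2003).
\bibitem{CH} Y.~Cornulier, P.~de la Harpe, Metric geometry of locally compact groups, EMS, 2016.
\bibitem{CHH} M.~Cowling, U.~Haagerup, R.~Howe, Almost $L^2$ matrix coefficients, J. Reine Angew. Math. 387 (1988).
\bibitem{De} P.~Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980).
\bibitem{Dr} V.~Drinfeld, The proof of Petersson's conjecture for GL(2) over a global field of characteristic $p$, Funct. Anal. Appl. 22 (1988).
\bibitem{GHS} W.~T.~Gan, M.~Harris, W.~Sawin, Local parameters of supercuspidal representations, Forum Math. Pi 12 (2024).
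\bibitem{GL} A.~Genestier, V.~Lafforgue, Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale, arXiv:1709.00978.
\bibitem{Ha} G.~Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III, J. Reine Angew. Math. 274/275 (1975).
\bibitem{HVZ} R.~Hazrat, N.~Vavilov, Z.~Zhang, Generation of relative commutator subgroups in Chevalley groups, Proc. Edinb. Math. Soc. 59 (2016).
\bibitem{LL} L.~Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002).
\bibitem{VL} V.~Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018).
\bibitem{LMR} A.~Lubotzky, S.~Mozes, M.~S.~Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, Publ. Math. IH\'ES 91 (2000).
\bibitem{Ma} G.~Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.
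\bibitem{Ne} A.~Nevo, Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups, Math. Res. Lett. 5 (1998).
\bibitem{Pi} R.~Pink, Compact subgroups of linear algebraic groups, J. Algebra 206 (1998).
\bibitem{Pr} G.~Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, Bull. Soc. Math. France 110 (1982).
\bibitem{Sh} Y.~Shalom, Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000).
\bibitem{SVW} Y.~Shalom, T.~N.~Venkataramana, G.~Willis, The Margulis--Zimmer conjecture for non-uniform arithmetic groups, arXiv:2607.17078.
\bibitem{SW} Y.~Shalom, G.~Willis, Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity, Geom. Funct. Anal. 23 (2013).
\bibitem{Ta} M.~Tadi\'c, Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case), Ann. Sci. \'ENS 19 (1986); Notes on representations of non-Archimedean SL$(n)$, Pacific J. Math. 152 (1992).
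\bibitem{Ve} T.~N.~Venkataramana, On Zariski dense subgroups of arithmetic groups, J. Algebra 108 (1987).
\bibitem{Wi} G.~Willis, The structure of totally disconnected, locally compact groups, Math. Ann. 300 (1994).
\end{thebibliography}

\end{document}
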